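# The classical content of intuitionistic Replacement

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathrm{IZF}_R$ be intuitionistic ZF formulated with Replacement instead of Collection. We show that every finite part of $\mathrm{IZF}_R$ has a realizability model whose double-negation universe is $V_\lambda$ for a *recursive* ordinal $\lambda$. So $\mathrm{IZF}_R$ does not prove the negative translation of "there is an uncountable ordinal". The same construction shows that it does not prove the translation of Borel determinacy, or even of a certain $\Sigma^1_1$ theorem of ZF, and that no negative interpretation of ZF in $\mathrm{IZF}_R$ preserves the natural numbers. Adding Grothendieck universes changes none of this. We also answer a question of Lubarsky: $\mathrm{IZF}_R$ is consistent with the negation of $\Delta_0$-Collection, so it does not prove IKP. Nor does it prove that an admissible set exists.

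## 1. Introduction

Intuitionistic ZF has two standard forms: Myhill's $\mathrm{IZF}_R$, with Replacement [My], and IZF, with Collection. Both become ZF when excluded middle is added. How much of ZF survives in $\mathrm{IZF}_R$ is a basic question about intuitionistic set theory.

### Previous results

Friedman [F2] interpreted ZF in IZF by a negative translation $\varphi\mapsto\varphi^N$; see also Grayson [Gr]. Powell [P] obtained an interpretation in $\mathrm{IZF}_R$ plus the axiom of double complement. Jeon and Hanson [JH] showed that this axiom is independent of IZF.

Friedman and Ščedrov [FS] proved that Replacement does not imply Collection; see also Goodman [Go]. Their paper also states that the two theories have different provably recursive functions. We use neither result.

Lubarsky [L] observed that the argument of [FS] gives the unprovability of $\Pi_1$-Collection. He asked whether $\mathrm{IZF}_R$ proves $\Delta_0$-Collection, and hence intuitionistic Kripke–Platek set theory IKP (his Question 4). He also asked whether IZF proves that admissible sets exist (Question 3).

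Recently Carneiro [C] showed that type theory with excluded middle, but without choice or description, proves the consistency of ZF. Without excluded middle, his argument needs the double negation of the well-foundedness of stable membership.

To my knowledge, it has remained open whether Replacement alone supports a negative translation of ZF.

### New results

$\mathrm{ZFC}^-$ is ZFC without Power Set, formulated with Collection. The sentence $\mathsf C$ is a fixed instance of $\Delta_0$-Collection with domain $\omega$, given in Section 6.

**Theorem A.** For every finite $F\subseteq\mathrm{IZF}_R$ there is a recursively enumerable relation $\prec$ on $\omega$ such that:

1. ZFC proves that $\prec$ is well-founded.
2. $\mathrm{ZFC}^-$ proves the following. If $\prec$ is well-founded of height $\lambda$ and $V_{\omega\cdot\lambda}$ exists, then $\lambda$ is a limit ordinal above $\omega$, and the theory
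$$F+\neg\mathsf C+\{\varphi^N: V_\lambda\models\varphi\}$$
is consistent.

Let $S$ be $\mathrm{ZFC}^-$ + "$V_\alpha$ exists for every countable $\alpha$". Let $\sigma$ be the $\Sigma^1_1$ sentence "$S$ has a countable $\omega$-model". Let BD be determinacy for coded Borel sets. ZF proves $\sigma$ and BD, so IZF proves $\sigma^N$ and $\mathrm{BD}^N$.

**Theorem B.** If ZF is consistent, then $\mathrm{IZF}_R+\neg\mathsf C$ is consistent with each of:

- (a) $(\text{every ordinal is recursive})^N$;
- (b) $\neg\sigma^N$;
- (c) $\neg\mathrm{BD}^N$.

More strongly, for each finite $F\subseteq\mathrm{IZF}_R$, ZFC proves that each of (a)–(c) is consistent with $F+\neg\mathsf C+\{\psi^N:\psi\text{ is a true }\Pi^1_1\text{ sentence}\}$.

The failure does not depend on the particular translation. A *negative interpretation* is given by arbitrary formulas for the domain, membership and equality. Atoms are doubly negated, and $\vee,\exists$ are read through their De Morgan duals. Call it *$\omega$-standard* if, for some formula $I$, $\mathrm{IZF}_R$ proves the negative reading of "$I$ is an isomorphism from the natural numbers of the translation $N$ onto those of the interpretation".

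**Theorem C.** If ZF is consistent, it has no $\omega$-standard negative interpretation in $\mathrm{IZF}_R$.

**Theorem D.** Theorems A–C remain true for $\mathrm{IZF}_R$ + "every set belongs to a Grothendieck universe", provided a proper class of inaccessibles is added to ZFC and to the consistency hypotheses. The theory $\mathrm{ZFC}^-$ in A(2) and the sentence $\sigma$ stay the same.

An *admissible set* is a transitive model of IKP, including Infinity.

**Theorem E.** If ZF is consistent, $\mathrm{IZF}_R$ does not prove that there is an admissible set.

Theorem B answers Lubarsky's Question 4, and Theorem E answers the Replacement version of his Question 3. I do not settle Question 3 for Collection. I also do not decide whether $\mathrm{IZF}_R$ and ZF are equiconsistent: the well-foundedness of $\prec$ is only $\Pi^1_1$, but it carries consistency strength. Theorem C rules out the usual kind of equiconsistency proof.

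### Method

Each set in the model carries a constant from a classical fragment $T$ of ZFC. Provable comparison of ranks is recursively enumerable and well-founded, so all ranks lie below a recursive ordinal. Modified realizability hides $T$ from negation. Replacement survives because a realizer of *uniqueness* must also work on the names that $T$ talks about. We use it to prune a witness down to a rank bounded inside $T$.

Pairing sets with terms comes from the Friedman–Myhill slash [My]. The realizability clauses follow McCarty [Mc]. The use of potential and actual realizers is Kreisel's modified realizability, in the form treated in [vO]; see [MS] for its models of IZF. The new steps are to make potential realizability a matter of provability in $T$, and the pruning lemma of Section 5.

## 2. Preliminaries

$\mathrm{IZF}_R$ has Extensionality, Pairing, Union, Power Set, Infinity, Separation, $\in$-Induction and Replacement:
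$$\forall x\in a\,\exists!y\,\varphi\ \to\ \exists b\,\forall x\in a\,\exists y\in b\,\varphi .$$
All schemes allow parameters. Given Separation, it suffices that Pairing, Union and Power Set supply supersets. As in [L], Infinity says that some set contains $\emptyset$, is closed under successor, and has only $\emptyset$ and successors of its members as members. This set is $\omega$.

### The negative translation

Define $\approx$ by $\in$-recursion:
$$x\approx y\ \leftrightarrow\ \forall u\in x\,\neg\neg\exists v\in y\,(u\approx v)\ \wedge\ \forall v\in y\,\neg\neg\exists u\in x\,(u\approx v).\tag{1}$$
To obtain $\varphi^N$, eliminate $\vee$ and $\exists$ by De Morgan's laws, replace $x=y$ by $\neg\neg\,x\approx y$, and replace $x\in y$ by $\neg\neg\exists v\in y\,(x\approx v)$. This is a one-step form of Friedman's translation. If $\mathrm{ZF}\vdash\varphi$, then $\mathrm{IZF}\vdash\varphi^N$.

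### The theory $T$

Fix a finite $F\subseteq\mathrm{IZF}_R$. We may assume that $F$ proves (1) and the finitely many fixed facts used in Section 6.

Take a finite part of ZFC sufficient for the arguments carried out "in $T$" below. Logic requires finitely many axioms, and so does each axiom of $F$. Let $T$ be the Henkin extension of this fragment: for each formula $\psi(v)$ of the extended language there is a constant $c_\psi$, with the axiom $\exists v\,\psi\to\psi(c_\psi)$. Thus $T$ is recursively enumerable, and each existential theorem of $T$ has a constant as a witness. We identify constants with natural numbers.

For constants $\alpha,\beta$ put
$$\alpha\prec\beta\iff T\vdash\text{“$\alpha,\beta$ are ordinals and $\alpha<\beta$”}.$$
By reflection, ZFC proves that the fragment has a transitive model. Expanding it to a model of $T$ gives an order-preserving map from $\prec$ into the ordinals. This proves Theorem A(1).

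Until the end of Section 6 we work in $\mathrm{ZFC}^-$ under the hypotheses of A(2). Let $h:\omega\to\lambda$ be the rank function of $\prec$; it is onto. There is a constant for $\omega$, and one for $\alpha+1$ whenever $\alpha$ is an ordinal constant. Hence $\lambda$ is a limit ordinal above $\omega$.

### Computations

Write $e\cdot n$ for Kleene application. Choose the numbering and a bijective pairing so that
$$0\cdot n=0,\qquad\langle0,0\rangle=0.$$
The components of $r$ are $r_0,r_1$. Put $n*r=\langle n,r\rangle+1$. The instruction "let $n*r=d$ in $t$" returns $0$ if $d=0$; otherwise it decodes $d$ and evaluates $t$. Any assertion $e\cdot n\in X$ includes convergence. Note that $T$ proves every true equation $e\cdot n=m$.

## 3. The model

### Formal names and realizers

These definitions are made inside $T$. A *formal name* is a set of pairs $(n,z)$, where $n\in\omega$ and $z$ is a formal name. Put
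$$\operatorname{dom}x=\{z:\exists n\,(n,z)\in x\},\qquad |x|=\sup\{|z|+1:z\in\operatorname{dom}x\}.$$
For each ordinal $\alpha$ there is a name
$$B_\alpha=\{(0,z):|z|<\alpha\},$$
and $|B_\alpha|\le\alpha$.

Define $[\varphi]\subseteq\omega$ as follows, with $\sqsubseteq$ an auxiliary symbol:

$$\begin{aligned}
[\bot]&=\{0\},\\
[x\in y]&=\{0\}\cup\{n*r:\ r\in[x=z]\text{ for some }(n,z)\in y\},\\
[x\sqsubseteq y]&=\{e:\ e\cdot n\in[z\in y]\text{ for all }(n,z)\in x\},\\
[x=y]&=\{r:\ r_0\in[x\sqsubseteq y],\ r_1\in[y\sqsubseteq x]\},\\
[\varphi\wedge\psi]&=\{r:\ r_0\in[\varphi],\ r_1\in[\psi]\},\\
[\varphi\vee\psi]&=\{\langle0,d\rangle:d\in[\varphi]\}\cup\{\langle1,d\rangle:d\in[\psi]\},\\
[\varphi\to\psi]&=\{e:\ e\cdot d\in[\psi]\text{ for all }d\in[\varphi]\},\\
[\forall x\,\varphi]&=\textstyle\bigcap_x[\varphi(x)],\qquad
[\exists x\,\varphi]=\bigcup_x[\varphi(x)].
\end{aligned}$$

The atomic clauses are a recursion on the natural sum of the two ranks. The other clauses translate each $\varphi$ into a formula "$e\in[\varphi]$". By induction on $\varphi$,
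$$T\vdash 0\in[\varphi]\quad\text{for all formal parameters.}\tag{2}$$
So $0$ serves as an error value of every type.

### Actual names and realizers

These definitions are made outside $T$. An *actual name* is a pair $x=(x^\circ,x^+)$ such that:

- $x^\circ$ is a constant that $T$ proves to be a formal name;
- $x^+$ is a set of pairs $(n,z)$, where $z$ is an actual name and $T\vdash(n,z^\circ)\in x^\circ$.

Its *value* is
$$\operatorname{val}x=\{\operatorname{val}z:(n,z)\in x^+\}.$$
For an ordinal constant $\alpha$, we also write $B_\alpha$ for the actual name consisting of a constant for the formal $B_\alpha$ and the set $\{(0,z):T\vdash|z^\circ|<\alpha\}$.

**Lemma 1.** The actual names form a set, and their values are exactly the elements of $V_\lambda$.

*Proof.* Let $\alpha_x$ be a constant for $|x^\circ|$. If $(n,z)\in x^+$, then $\alpha_z\prec\alpha_x$. By induction, $x$ has set-theoretic rank below $\omega\cdot(h(\alpha_x)+2)$, and $\operatorname{val}x$ has rank at most $h(\alpha_x)$. So all actual names lie in $V_{\omega\cdot\lambda}$, and all values lie in $V_\lambda$.

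Conversely, we show by $\prec$-induction on the ordinal constant $\alpha$ that every set $A$ of rank at most $h(\alpha)$ is the value of a name with constant $B_\alpha^\circ$. Take
$$x^+=\{(0,z)\in B_\alpha^+:\operatorname{val}z\in A\}.$$
Each element of $A$ has rank at most $h(\beta)$ for some $\beta\prec\alpha$. It is therefore the value of some $z$ with constant $B_\beta^\circ$, and $(0,z)\in B_\alpha^+$. Thus $\operatorname{val}x=A$. ∎

For a sentence $\varphi$ with actual parameters, let $\varphi^\circ$ be the result of replacing each parameter by its constant. Define the set $[\![\varphi]\!]$ of *actual realizers* by the clauses for $[\varphi]$, with three changes:

1. Names are actual names, and "$(n,z)\in x$" means $(n,z)\in x^+$.
2. The set $\{0\}$ is deleted from the first two clauses. In particular, $[\![\bot]\!]=\emptyset$.
3. In every clause, $e\in[\![\varphi]\!]$ additionally requires $T\vdash e\in[\varphi^\circ]$.

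Call $\varphi$ *true*, written $\mathfrak M\models\varphi$, if $[\![\varphi]\!]\neq\emptyset$.

## 4. Soundness apart from Replacement

We write $\|\varphi\|$ for either kind of realizer set. Each argument in this section is read twice: first inside $T$ for formal names, then outside $T$ for actual names.

When the second reading constructs a name, its constant is a witness for the formal name built by the same recipe. The provability conditions needed in the second reading are then instances of the first reading, because $T$ proves the relevant computations. The error case of a "let" is harmless in the first reading by (2), and never occurs in the second.

### Logic and equality

The usual combinators realize the propositional axioms, and $0$ realizes $\bot\to\varphi$. Application validates modus ponens. The identity realizes $\forall x\,\varphi\to\varphi(y)$ and $\varphi(y)\to\exists x\,\varphi$. The two quantifier rules leave the realizer unchanged.

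By the recursion theorem, choose $i=\langle f,f\rangle$ with $f\cdot n=n*i$. Induction on $x$ gives $i\in\|x=x\|$. Consequently,
$$(n,z)\in x\ \Longrightarrow\ n*i\in\|z\in x\|.$$
Symmetry is realized by $r^{-1}=\langle r_1,r_0\rangle$.

For transitivity, the recursion and s-m-n theorems give total computable operations $\circ$ and $K$ with
$$r\circ s=\langle K(r_0,s_0),K(s_1,r_1)\rangle,$$
$$K(f,g)\cdot n=\text{let }m*r'=f\cdot n\text{ in let }k*s'=g\cdot m\text{ in }k*(r'\circ s').$$
Induction on $y$ shows that $r\in\|x=y\|$ and $s\in\|y=z\|$ imply $r\circ s\in\|x=z\|$.

If $r\in\|x=x'\|$ and $n*s\in\|x\in y\|$, then $n*(r^{-1}\circ s)\in\|x'\in y\|$. If instead $r\in\|y=y'\|$, take $(n,z)\in y$ with $s\in\|x=z\|$. Then $r_0\cdot n\in\|z\in y'\|$, and the previous step gives a realizer of $x\in y'$.

Thus intuitionistic logic with equality is sound. In particular, for each $\varphi$ there is a partial computable operation $\operatorname{sub}$ with
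$$r\in\|x=y\|,\ d\in\|\varphi(x)\|\ \Longrightarrow\ \operatorname{sub}(r,d)\in\|\varphi(y)\|.$$

**Lemma 2 (bounded quantifiers).**

1. If $e\in\|\forall x\in a\,\varphi\|$ and $(n,x)\in a$, then $e\cdot(n*i)\in\|\varphi(x)\|$.
2. Suppose $g\cdot n\in\|\varphi(x)\|$ for all $(n,x)\in a$. In the actual reading, suppose also that $T$ proves the formal version of this. Then a member of $\|\forall x\in a\,\varphi\|$ is computable from $g$.
3. If $(n,x)\in a$ and $d\in\|\varphi(x)\|$, then $\langle n*i,d\rangle\in\|\exists x\in a\,\varphi\|$.

*Proof.* Parts 1 and 3 are immediate. For part 2, use $d\mapsto\text{let }n*r=d\text{ in }\operatorname{sub}(r^{-1},g\cdot n)$. ∎

### The axioms

We use Lemma 2 freely. None of the programs below depends on the names involved.

*Extensionality.* If $e\in\|\forall z\,(z\in a\leftrightarrow z\in b)\|$, then the two maps $n\mapsto e_0\cdot(n*i)$ and $n\mapsto e_1\cdot(n*i)$ form a realizer of $a=b$.

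*Pairing and Union.* Use $B_\alpha$, with $\alpha$ above the ranks of the given names. The required memberships are realized by $0*i$.

*Separation.* Put
$$c=\{(\langle n,d\rangle,x):(n,x)\in a,\ d\in\|\varphi(x)\|\}.$$
The map $\langle n,d\rangle\mapsto\langle n*i,d\rangle$ gives $\forall x\in c\,(x\in a\wedge\varphi)$. The map $n\mapsto(d\mapsto\langle n,d\rangle*i)$ gives $\forall x\in a\,(\varphi\to x\in c)$.

*Power Set.* Given $x$ and $e\in\|\forall v\,(v\in x\to v\in a)\|$, put
$$z=\{(d,u):u\in\operatorname{dom}a,\ d\in\|u\in x\|\}.$$
Then $|z|\le|a|$, and the identity gives $\forall u\in z\,(u\in x)$.

Conversely, let $d\in\|v\in x\|$. Apart from the error case, $e\cdot d=n*r$ with $(n,u)\in a$ and $r\in\|v=u\|$. Then $d'=\operatorname{sub}(r,d)\in\|u\in x\|$, so $d'*r\in\|v\in z\|$.

By Extensionality we compute from $e$ some $s\in\|x=z\|$. Hence $0*s\in\|x\in B_{|a|+1}\|$.

*Infinity.* Put $\bar n=\{(k,\bar k):k<n\}$ and $\bar\omega=\{(n,\bar n):n\in\omega\}$. Emptiness of $\bar0$ is realized vacuously. Uniformly in $n$, the statement $\overline{n+1}=\bar n\cup\{\bar n\}$ is realized by the following data:

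- $n*i$, for $\bar n\in\overline{n+1}$;
- $k\mapsto k*i$, for $\bar n\subseteq\overline{n+1}$;
- the map sending $k<n$ to $\langle0,k*i\rangle$ and $n$ to $\langle1,i\rangle$, for the remaining inclusion.

The label of a member of $\bar\omega$ determines its successor, whether it is zero, and otherwise its predecessor. So $\bar\omega$ witnesses Infinity.

*$\in$-Induction.* Let $e\in\|\forall x\,(\forall y\in x\,\varphi(y)\to\varphi(x))\|$. By the recursion theorem, compute from $e$ an index $g$ with
$$g\cdot d=\text{let }n*r=d\text{ in }\operatorname{sub}(r^{-1},e\cdot g).$$
By induction on $x$, we have $g\in\|\forall y\in x\,\varphi(y)\|$ and hence $e\cdot g\in\|\varphi(x)\|$.

## 5. Replacement

Here the two readings differ, so we give both. The next lemma says that a realizer of $y=w$ can be used to cut $y$ down to the rank of $w$. This works for an actual $y$ even when $w$ is only a formal name.

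In $T$, define by recursion on $y$
$$P(y,w,r)=\{(n,P(u,v,s)):\ (n,u)\in y,\ r_0\cdot n=m*s,\ (m,v)\in w,\ s\in[u=v]\}.$$
By induction, $|P(y,w,r)|\le|w|$. The recursion theorem gives a total computable function $\pi$ such that
$$\pi(r)=\langle g,g\rangle,\qquad g\cdot n=\text{let }m*s=r_0\cdot n\text{ in }n*\pi(s).$$
Note that $\pi(r)^{-1}=\pi(r)$.

**Lemma 3 (pruning).**

1. $T$ proves: if $r\in[y=w]$, then $\pi(r)\in[y=P(y,w,r)]$.
2. Let $y$ be an actual name, and let $w$ be a constant that $T$ proves to be a formal name. Suppose that $T\vdash r\in[y^\circ=w]$, and that $r\in[\![y=y']\!]$ for some actual $y'$. Then there is an actual name $y^*$ such that
$$T\vdash (y^*)^\circ=P(y^\circ,w,r)\qquad\text{and}\qquad\pi(r)\in[\![y=y^*]\!].$$

*Proof.* (1) Use induction on $y$, and write $P=P(y,w,r)$.

Let $(n,u)\in y$. Then $r_0\cdot n\in[u\in w]$. If this number is $0$, then $g\cdot n=0\in[u\in P]$. Otherwise it is $m*s$, where $s\in[u=v]$ for some $(m,v)\in w$. Then $(n,P(u,v,s))\in P$, and the induction hypothesis gives $\pi(s)\in[u=P(u,v,s)]$. So $g\cdot n\in[u\in P]$.

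Conversely, every member of $P$ has the form $(n,P(u,v,s))$ with such $u,v,s$. By the symmetry of $\pi(s)$,
$$g\cdot n=n*\pi(s)\in[P(u,v,s)\in y].$$

(2) Construct $y^*$ by recursion on $y$. Let $(n,u)\in y^+$. Since $r$ is an actual realizer, $r_0\cdot n$ is not the error value. It equals $m*s$, where $s\in[\![u=u']\!]$ for some actual $u'$.

Now $T$ proves both $r_0\cdot n=m*s$ and $r_0\cdot n\in[u^\circ\in w]$. So there is a witness constant $v$ with
$$T\vdash(m,v)\in w\ \wedge\ s\in[u^\circ=v].$$
The recursion, applied to $u,v,s$, supplies $u^*$. Moreover, $T\vdash(n,(u^*)^\circ)\in P(y^\circ,w,r)$.

Let $y^*$ consist of a constant for $P(y^\circ,w,r)$ and the set $\{(n,u^*):(n,u)\in y^+\}$. This is an actual name. The number $g\cdot n=n*\pi(s)$ lies in both $[\![u\in y^*]\!]$ and $[\![u^*\in y]\!]$. Part (1) supplies the provability conditions, so $\pi(r)\in[\![y=y^*]\!]$. ∎

**Proposition 4.** Every Replacement axiom in $F$ is realized.

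*Proof.* Suppose
$$e\in\big\|\forall x\in a\,\exists y\,\big(\varphi(x,y)\wedge\forall y'(\varphi(x,y')\to y=y')\big)\big\|.$$
For $(n,x)\in a$, compute $e\cdot(n*i)=\langle d,t\rangle$. For some name $y$,
$$d\in\|\varphi(x,y)\|,\qquad t\in\|\forall y'(\varphi(x,y')\to y=y')\|.$$
Put $r=t\cdot d$. Then $r\in\|y=y\|$.

*Formal reading.* By Collection in $T$ there is an ordinal $\alpha$, depending only on $a$ and the parameters, such that for all $x\in\operatorname{dom}a$ and $d\in\omega$,
$$\exists w\ \big(d\in[\varphi(x,w)]\big)\ \to\ \exists w\ \big(|w|<\alpha\wedge d\in[\varphi(x,w)]\big).\tag{3}$$
Take such a $w$ for our $x$ and $d$. The realizer $t$ works for every $y'$, so the same number $r$ lies in $[y=w]$. Put $y^*=P(y,w,r)$. Then $|y^*|<\alpha$ and $\pi(r)\in[y=y^*]$.

*Actual reading.* Let $\alpha$ be a constant witnessing (3) for $a^\circ$ and the constants of the parameters. Since $T\vdash d\in[\varphi^\circ(x^\circ,y^\circ)]$, there is a constant $w$ with
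$$T\vdash |w|<\alpha\ \wedge\ d\in[\varphi^\circ(x^\circ,w)].$$
The provability condition on $t$ gives $T\vdash r\in[y^\circ=w]$. We also have $r\in[\![y=y]\!]$. Lemma 3(2) therefore gives an actual $y^*$ with $T\vdash|(y^*)^\circ|<\alpha$ and $\pi(r)\in[\![y=y^*]\!]$.

In both readings, $(0,y^*)\in B_\alpha$, and so
$$\langle0*i,\ \operatorname{sub}(\pi(r),d)\rangle\in\|\exists y\in B_\alpha\,\varphi(x,y)\|.$$
This number was computed from $e$ and $n$ alone. Lemma 2 now gives a realizer of $\forall x\in a\,\exists y\in B_\alpha\,\varphi$. ∎

The true sentences therefore include $F$, are closed under intuitionistic consequence, and do not include $\bot$.

### Grothendieck universes

A *Grothendieck universe* is a transitive set $U\ni\omega$ that is closed under pairs, unions and power sets, and contains the range of every function $f:a\to U$ with $a\in U$.

**Proposition 5.** If $T$ also asserts that there is a proper class of inaccessibles, then "every set belongs to a Grothendieck universe" is realized.

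*Proof.* Given a name, take an inaccessible $\kappa$ above its rank and put $U=B_\kappa$. Transitivity and $\bar\omega\in U$ are immediate. By Lemma 2, it suffices to verify closure for names of rank below $\kappa$.

The Power Set argument shows that every subset of a member of $U$ belongs to $U$, since there $|z|\le|a|$. The supersets $B_\alpha$ used for Pairing, Union and Power Set have $\alpha<\kappa$, so they belong to $U$. This gives closure under those three operations.

For ranges, repeat Proposition 4 with $\varphi(x,y)$ saying $f(x)=y$. The realizer of $y\in U$ lets us replace $y$, using $\operatorname{sub}$, by a name of rank below $\kappa$. Thus (3) is needed only for witnesses $w$ of rank below $\kappa$. Since $\omega\times\operatorname{dom}a$ has size less than $\kappa$, we can take $\alpha<\kappa$. The range is then a subset of $B_\alpha\in U$. None of these realizers depends on $\kappa$. ∎

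## 6. The negative fragment of the model

The *negative* formulas are generated from $\bot$ by $\wedge$, $\forall$, and implications $\varphi\to\psi$ with $\psi$ negative and $\varphi$ arbitrary. Every negation and every $\varphi^N$ is negative.

**Lemma 6.** Truth in $\mathfrak M$ obeys the classical clauses for $\wedge$, $\vee$ and $\exists$. For negative sentences it also obeys those for $\to$ and $\forall$. Every true negative sentence has $0$ as an actual realizer.

*Proof.* The first statement is immediate. Prove the others together by induction, noting that $0$ meets every provability condition by (2).

If $\varphi$ is not true, or if $0\in[\![\psi]\!]$, then $0\in[\![\varphi\to\psi]\!]$. If $\varphi$ is true and $\psi$ is not, there is no realizer. If all instances of a negative $\psi(x)$ are true, then $0$ realizes all of them, so it realizes $\forall x\,\psi$. For conjunction use $\langle0,0\rangle=0$. ∎

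**Proposition 7.** $\mathfrak M\models\varphi^N(\vec x)$ if and only if $V_\lambda\models\varphi(\operatorname{val}\vec x)$.

*Proof.* Induction on names shows that $\mathfrak M\models x=y$ implies $\operatorname{val}x=\operatorname{val}y$. It follows that
$$\operatorname{val}x=\{\operatorname{val}u:\mathfrak M\models u\in x\}.\tag{4}$$

Equivalence (1) is true in $\mathfrak M$, and Lemma 6 evaluates its right side classically. By (4) and induction on the rank of $\operatorname{val}x$,
$$\mathfrak M\models x\approx y\iff\operatorname{val}x=\operatorname{val}y.$$
Together with (4), this proves the atomic cases. The general case follows by induction on $\varphi$, using Lemmas 1 and 6. ∎

### The failing instance of $\Delta_0$-Collection

Let $\theta(k,f)$ be the following formula, which is $\Delta_0$ in the parameters $\omega$ and $R$:
$$\exists u\,\big((k,u)\in f\big)\ \wedge\ \forall(l,u)\in f\ \forall m\in\omega\,\big(mRl\to\neg\neg\exists v\in u\ (m,v)\in f\big).$$
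Define $\mathsf C$ to be
$$\forall R\,\big(\forall k\in\omega\,\exists f\,\theta(k,f)\ \to\ \exists b\,\forall k\in\omega\,\exists f\in b\ \theta(k,f)\big).$$

**Proposition 8.** $\mathfrak M\models\neg\mathsf C$.

*Proof.* First argue in $\mathrm{IZF}_R$. Define $Q$ by $\in$-recursion on $u$:
$$Q(k,u)\ \leftrightarrow\ \forall m\in\omega\,\big(mRk\to\neg\neg\exists v\in u\ Q(m,v)\big).$$
The right side is negative, so $\neg\neg Q\to Q$.

If $k\in\omega$ and $Q(k,u)$, then $\theta(k,f)$ holds for $f=\{(l,v)\in\omega\times\mathrm{TC}(\{u\}):Q(l,v)\}$. Conversely, if $\theta(k,f)$, then $\in$-induction gives $Q(l,u)$ for every $(l,u)\in f$. Passing to the transitive closure of a collecting set, we see that $\mathsf C$ implies
$$\forall k\in\omega\,\exists u\,\neg\neg Q(k,u)\ \to\ \exists b\,\forall k\in\omega\,\exists u\in b\ Q(k,u).\tag{5}$$

Now take an actual name $E$ whose value is $\prec$. By Separation in $\mathfrak M$, let $R$ be the set of pairs $(m,k)\in\omega\times\omega$ satisfying $((m,k)\in E)^N$. For names of natural numbers, Proposition 7 gives
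$$\mathfrak M\models mRk\iff\operatorname{val}m\prec\operatorname{val}k.$$
Lemma 6, (4), and induction on the rank of $\operatorname{val}u$ then give
$$\mathfrak M\models Q(k,u)\iff h(\operatorname{val}k)\le\operatorname{rank}(\operatorname{val}u).$$

By Lemma 1, for each such $k$ some $u$ makes $Q(k,u)$ true. Then $0$ realizes $\neg\neg Q(k,u)$. Hence $0$ realizes the premise of (5).

A witness $b$ for the conclusion would have $\operatorname{rank}(\operatorname{val}b)\ge\lambda$, contrary to Lemma 1. So $\mathsf C$ is not true, and $\neg\mathsf C$ is true by Lemma 6. ∎

Propositions 7 and 8, with soundness, complete the proof of Theorem A.

## 7. Proofs of Theorems B, C and D

Fix a finite $F$ and work in ZFC. The height $\lambda$ of the recursively enumerable well-founded relation $\prec$ is a recursive ordinal. Every $\omega$-model of $\mathrm{ZFC}^-$ satisfies all true $\Pi^1_1$ sentences, including "$\prec$ is well-founded". It is also correct about the consistency of any theory it contains.

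**Theorem B(a).** Apply Theorem A in $V$. The structure $V_\lambda$ satisfies "every ordinal is recursive". It contains all reals, so it satisfies every true $\Pi^1_1$ sentence.

**Theorem B(b).** The structure $H(\beth_{\omega_1}^+)$ satisfies $S$, so $\sigma$ holds. We need an $\omega$-model $\mathfrak N$ of $S+\neg\sigma$. This is Friedman's $\omega$-model incompleteness theorem [Si, §VIII.5], and we recall the proof.

Let $\tau$ be the $\Pi^1_1$ sentence "every countable $\omega$-model of $S$ satisfies $\sigma$". If $\tau$ were true, then $S+\sigma+\tau$ would hold in $H(\beth_{\omega_1}^+)$. But that theory proves its own consistency: $\sigma$ supplies an $\omega$-model of $S$, which satisfies $\sigma$ by $\tau$, and satisfies $\tau$ by downward absoluteness. This contradicts Gödel's second incompleteness theorem. So $\tau$ is false, and $\mathfrak N$ exists.

Inside $\mathfrak N$, the ordinal $\omega\cdot\lambda$ is countable, so Theorem A(2) applies. The structure $V_\lambda^{\mathfrak N}$ contains all reals of $\mathfrak N$. It therefore satisfies $\neg\sigma$ and every true $\Pi^1_1$ sentence.

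**Theorem B(c).** We use the following theorem of Friedman [F1], sharpened by Martin; see [H].

> For every infinite recursive ordinal $\gamma$, there is a transitive model of $\mathrm{ZFC}^-$ that contains $\gamma$, satisfies "$V_\gamma$ exists", and does not satisfy BD.

Apply Theorem A(2) inside such a model, with $\gamma=\omega\cdot\lambda$. BD is a sentence of second-order arithmetic, so it also fails in the $V_\lambda$ of that model.

This proves the strong form of Theorem B. An inconsistency involving all of $\mathrm{IZF}_R$ would involve some finite $F$. ZFC would then prove both that this inconsistency exists and that it does not. The relative consistency statements follow. ∎

**Theorem C.** Suppose there is an $\omega$-standard negative interpretation. Let $Z_0$ be a finite part of ZF, including the equality axioms, that proves $\sigma$ and the basic facts about arithmetic. Choose $F$ to prove the translations of $Z_0$, the nonemptiness of the domain, and the isomorphism statement.

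Build $\mathfrak M$ for this $F$ inside the model $\mathfrak N$ from B(b). Consider the classical structure on the set of actual names whose relations are given by truth in $\mathfrak M$ of the interpreting formulas and of $I$. By Lemma 6, negative readings are evaluated classically in this structure.

Thus $\mathfrak N$ contains a set model of $Z_0$. By Proposition 7 and the isomorphism statement, it is an $\omega$-model. It satisfies $\sigma$, and $\Sigma^1_1$ sentences are upward absolute from $\omega$-models. Hence $\mathfrak N\models\sigma$, a contradiction. This argument takes place in ZFC, so ZF would be inconsistent. ∎

**Theorem D.** Include a proper class of inaccessibles in $T$ and use Proposition 5. Reflection in the strengthened metatheory again shows that $\prec$ is well-founded. The construction outside $T$ still needs only the well-foundedness of $\prec$ and the existence of $V_{\omega\cdot\lambda}$, so the proofs above apply unchanged. ∎

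## 8. Admissible sets: proof of Theorem E

This proof uses the ordinary slash together with the same rank bound.

### A consequence of admissibility

Work in $\mathrm{IZF}_R$. Let $A$ be admissible. Let $R\subseteq\omega\times\omega$ and $D,X\subseteq\omega$ be recursively enumerable, so that they belong to $A$. Write $p$ for $0\in X\vee0\notin X$, and define by $\in$-recursion
$$q(u)=\{k\in\omega:\ \forall m\in\omega\,(mRk\to p\vee\exists v\in u\ \ m\in q(v))\}.$$

IKP proves $\Sigma$-Recursion and $\Sigma$-Collection [L, §2]. So this recursion defines a $\Sigma$ function in $A$, which agrees with $q$ by $\in$-induction. Therefore
$$\forall k\in D\,\exists u\in A\ k\in q(u)\ \to\ \exists b\in A\,\forall k\in D\,\exists u\in b\ k\in q(u).\tag{6}$$

Suppose $\mathrm{IZF}_R$ proves that an admissible set exists. Choose a finite $F$ that proves this, the general statement (6), the recursion equation for $q$, and basic arithmetic. We may take its Pairing, Union, Power Set, Separation and Replacement axioms in the form
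$$\exists b\,\forall z\,(z\in b\leftrightarrow\chi(z)).\tag{7}$$
For Replacement, $\chi(z)$ is $\exists x\in a\,\forall y\,(\varphi(x,y)\leftrightarrow y=z)$.

Work in ZFC. Form $T,\prec,h,\lambda$ as in Section 2, with $T\vdash F$, and identify constants that $T$ proves equal.

### The slash model

A name is now a pair $x=(x^\circ,x^+)$, where $x^\circ$ is a constant and $x^+$ is a set of names $z$ with $T\vdash z^\circ\in x^\circ$. As in Lemma 1, the names form a set, and
$$\rho(x):=\sup\{\rho(z)+1:z\in x^+\}<\lambda.$$

Define $\Vdash$ as follows:

- $\Vdash x\in y$ iff $x\in y^+$; $\Vdash x=y$ iff $x=y$; and $\nVdash\bot$.
- The clauses for $\wedge,\vee,\exists$ are Tarski's.
- The clauses for $\to,\forall$ are Tarski's, together with the requirement that $T$ proves the sentence with each name replaced by its constant.

Then $\Vdash\varphi$ implies $T\vdash\varphi^\circ$, and induction on derivations shows that intuitionistic logic is sound. The axioms of $F$ are provable in $T$, and they are slashed for these reasons:

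- For (7), pair a witness constant for $b$ with the set $\{z:\ \Vdash\chi(z)\}$.
- If the premise of Extensionality is slashed, both components of the two names agree.
- $\in$-Induction follows by induction on $\rho$.
- For Infinity, let $\hat n$ pair the constant for $n$ with $\{\hat k:k<n\}$. Let $\hat\omega$ pair the constant for $\omega$ with $\{\hat n:n\in\omega\}$.

A $\Sigma^0_1$ sentence is slashed exactly when it is true. Indeed, $F$ proves the true ones, and $T$ has a transitive model.

### The contradiction

By soundness there is a name $A$ with $\Vdash$ "$A$ is admissible". Since $h$ is onto $\lambda$, choose $k_0$ with $h(k_0)=\rho(A)$.

Let $R$ and $D$ be the names defined by recursive enumerations of $\prec$ and of $\{k:k\prec k_0\}$. Let $X$ be the name defined by an enumeration for which "$0\in X$" is independent of $T$; one exists by the Gödel–Rosser theorem. Then $T\vdash p^\circ$, because $T$ is classical. But $\nVdash p$, because $T$ proves neither disjunct.

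Evaluate the recursion equation for $q$. Since $T\vdash p^\circ$, all the provability requirements hold. Since $\nVdash p$, we get
$$\Vdash\hat k\in q(u)\iff\text{for each }m\prec k\text{ there is }v\in u^+\text{ with }\Vdash\hat m\in q(v).$$
By induction on $\rho(u)$,
$$\Vdash\hat k\in q(u)\iff h(k)\le\rho(u).$$

If $k\prec k_0$, then $h(k)<\rho(A)$, so some $u\in A^+$ has $h(k)\le\rho(u)$. Also $T$ proves the premise of (6), since it proves $p^\circ$ and that $A^\circ$ is inhabited. So the premise of (6) is slashed.

Its conclusion gives $b\in A^+$ with $\rho(b)>h(k)$ for every $k\prec k_0$. Hence $\rho(b)\ge h(k_0)=\rho(A)$, contradicting $b\in A^+$.

The argument was carried out in ZFC for the given $F$. So if ZF is consistent, no such $F$ exists. ∎

## References

- [C] M. Carneiro, *CIC + EM ⊢ Con(ZF): the consistency of ZF in type theory with excluded middle and no choice*, arXiv:2609.23143.
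- [F1] H. Friedman, Higher set theory and mathematical practice, *Ann. Math. Logic* 2 (1971), 325–357.
- [F2] H. Friedman, The consistency of classical set theory relative to a set theory with intuitionistic logic, *J. Symbolic Logic* 38 (1973), 315–319.
- [FS] H. Friedman and A. Ščedrov, The lack of definable witnesses and provably recursive functions in intuitionistic set theories, *Adv. Math.* 57 (1985), 1–13.
- [Go] N. Goodman, Replacement and collection in intuitionistic set theory, *J. Symbolic Logic* 50 (1985).
- [Gr] R. Grayson, Heyting-valued models for intuitionistic set theory, in *Applications of Sheaves*, Lecture Notes in Math. 753, Springer, 1979.
- [H] S. Hachtman, Calibrating determinacy strength in levels of the Borel hierarchy, *J. Symbolic Logic* 82 (2017).
- [JH] H. Jeon and J. E. Hanson, *The Axiom of Double Complement and its opposites*, arXiv:2606.00861.
- [L] R. Lubarsky, IKP and friends, *J. Symbolic Logic* 67 (2002); arXiv:1510.00463.
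- [Mc] D. C. McCarty, Realizability and recursive set theory, *Ann. Pure Appl. Logic* 32 (1986).
- [MS] S. Maschio and T. Streicher, *Models of intuitionistic set theory in subtoposes of nested realizability toposes*, arXiv:1407.2287.
- [My] J. Myhill, Some properties of intuitionistic Zermelo–Fraenkel set theory, in *Cambridge Summer School in Mathematical Logic*, Lecture Notes in Math. 337, Springer, 1973.
- [P] W. Powell, Extending Gödel's negative interpretation to ZF, *J. Symbolic Logic* 40 (1975).
- [Si] S. Simpson, *Subsystems of Second Order Arithmetic*, 2nd ed., Cambridge University Press, 2009.
- [vO] J. van Oosten, The modified realizability topos, *J. Pure Appl. Algebra* 116 (1997).
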